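\documentclass{amsart}
\usepackage{amsmath, amssymb, hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcounter{myremark}[section]
\newcommand{\rmk}{\medskip\stepcounter{myremark}{\bf Remark \arabic{section}.\arabic{myremark}}. }

\title{Classification of Ricci-Flat 4-Manifolds with a Bounded Circle Action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose a Killing field of bounded length on a complete orientable Ricci-flat 4-manifold generates a circle action that is free outside a compact set. We prove the metric is flat, multi-Taub-NUT, Schwarzschild, or Taub-bolt. This gives Euclidean black hole uniqueness for non-rotating instantons with a bounded Killing field, with no hypothesis on the topology.
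\end{abstract}

\section{Introduction}

We classify the complete Ricci-flat 4-manifolds on which a bounded Killing field generates a circle action that is free at infinity. Nothing is assumed about the topology, the holonomy, the curvature decay or the volume growth. This settles the non-rotating, asymptotically locally flat case of the classification problem for symmetric instantons, which goes back to Gibbons and Hawking \cite{GH}.

\begin{theorem}\label{ThmI}
Let $(N^4,g)$ be complete, connected, orientable and Ricci-flat. Suppose $X\not\equiv0$ is a Killing field of bounded length whose flow is a circle action, free outside a compact set. Then $g$ is flat, or is a multi-Taub-NUT, Schwarzschild, or Taub-bolt metric.
\end{theorem}

\begin{theorem}\label{ThmII}
Let $(N^4,g)$ be complete, connected, orientable, Ricci-flat and not flat. Suppose it is ALF of cyclic type, with Euler number $e$ at infinity, and has a bounded Killing field $X\not\equiv0$. If $e=0$ then $g$ is a Schwarzschild metric. If $|e|=1$ it is Taub-NUT or Taub-bolt. If $|e|\ge2$ it is multi-Taub-NUT with $|e|$ centers.
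\end{theorem}

Here \emph{ALF of cyclic type} means the following. Outside a compact set, $N$ is a principal circle bundle of Euler number $e$ over the exterior of a ball in $\RR^3$. There are a connection form $\eta$ and a number $\delta\in(0,1]$ so that, with $g_0=dx^2+\eta^2$ and $j\le2$,
\[
|\nabla^j(g-g_0)|=O(|x|^{-\delta-j}),\qquad |\nabla^jd\eta|=O(|x|^{-1-\delta-j}).
\]
Manifolds asymptotic to $\RR^3\times S^1$ have $e=0$.

The metrics in the theorems live on circle bundles with a connection form $\theta$, whose integral over a fiber we call $\ell$. The multi-Taub-NUT metrics \cite{Haw} are
\begin{equation}\label{EqnMTN}
g=f\,dx^2+f^{-1}\theta^2,\qquad f=1+\frac{\ell}{4\pi}\sum_{i}\frac1{|x-x_i|},\qquad d\theta=\pm*df,
\end{equation}
for finitely many distinct $x_i\in\RR^3$. The other two belong to the family
\begin{equation}\label{EqnBolt}
\begin{gathered}
g=V\theta^2+V^{-1}dR^2+(R^2-n^2)g_{S^2},\\
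V=\frac{R^2-2mR+n^2}{R^2-n^2},\qquad d\theta=\pm2n\,dA_{S^2}.
\end{gathered}
\end{equation}
Schwarzschild has $n=0$, and Taub-bolt \cite{Page} has $m=\frac54|n|$.

Our motivation is the Euclidean black hole uniqueness conjecture \cite{Lap}, that the only non-flat asymptotically flat instantons are the Kerr metrics. Chen and Teo \cite{ChT} disproved it, and Li and Sun \cite{LS} found counterexamples with arbitrarily large $b_2$. These examples all have a bounded Killing field, and they all rotate: the end is modeled on the quotient of $\RR^4$ by a screw motion with non-trivial angle. Theorem \ref{ThmII} shows that, among instantons with a bounded Killing field, the conjecture can fail only through rotation. In particular, however many isolated fixed points (nuts) and fixed surfaces (bolts) are allowed, a non-rotating instanton cannot contain two bolts, or a nut and a bolt, or two nuts of opposite orientation.

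The proof runs as follows. Scale $X$ so that $V=|X|^2$ has supremum $1$. Splitting $dX_\flat$ into self-dual and anti-self-dual parts splits $1-V$ into a sum $a+b$ of two non-negative superharmonic functions. If one of them vanishes, we obtain (\ref{EqnMTN}). If both are positive, we put two metrics on the orbit space $(Q,g_Q)$, namely
\begin{equation}\label{EqnHpm}
h_\pm=\tfrac14\left(\sqrt{V+ab}\,\pm\sqrt V\right)^2g_Q .
\end{equation}
In \S\ref{SubSecConformal} we show that both have non-negative scalar curvature, whatever the twist of $X$. They join smoothly across the bolts, and $h_+$ has an asymptotically flat end of mass zero.

The joined space is not a complete manifold. It has orbifold edges along the exceptional orbits, cone points at the nuts, and a second end whose regularity we do not know. In \S\ref{SubSecPMT} we prove a form of positive mass rigidity that tolerates all three. It shows the joined space is flat. A nut would be a non-flat cone point, so there are none, and (\ref{EqnBolt}) follows by integration.

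It remains to produce the asymptotically flat end. The energy is finite by Weber's theorem \cite{Web}, so curvature decays quadratically by Cheeger-Tian \cite{CT}. In \S\ref{SubSecEnd} we show that a bounded circle action forces at most cubic volume growth, and deduce that $b_1(N)=0$. The end of $Q$ is then simply connected, which prevents it from collapsing.

\rmk
The closest earlier results are those of Simon \cite{Sim}, Mars and Simon \cite{MS1}, and Aksteiner, Andersson, Dahl, Nilsson and Simon \cite{AADNS}. They prove uniqueness theorems for circle-symmetric instantons by divergence identities, assuming both the asymptotics and the topology (that of Kerr, Taub-bolt or Chen-Teo). Rotation is allowed in \cite{Sim} and \cite{AADNS}, so our theorems do not contain theirs. Other classifications assume the metric is static \cite{BM}, hyperk\"ahler \cite{Min}, or Hermitian \cite{BG}, \cite{MLi}. Without any symmetry, Li and Zhang \cite{LZ} have recently classified the instantons with the homology of $\RR^4$.

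\rmk
Conformal doubling across a horizon is the method of Bunting and Masood-ul-Alam \cite{BM}, and (\ref{EqnHpm}) reduces to their metrics when $X$ is static. Conformal factors depending on two potentials occur in the theory of charged static black holes \cite{Mas}, \cite{MS2}. Up to normalization, $a$ and $b$ are the Ernst potentials used in the works above. Our positive mass argument is an adaptation of Witten's \cite{Wit}; for related theorems with edge and point singularities see \cite{LM}.

\rmk
The hypotheses of Theorem \ref{ThmI} are needed. Eguchi-Hanson has an unbounded circle action that is free at infinity. On the examples of \cite{LS}, the bounded Killing field has non-closed orbits if the rotation angle is irrational, and has exceptional orbits reaching infinity if it is rational. We do not classify the rotating instantons, nor those without symmetry.

\rmk
We use \cite{Web} only to know that the energy is finite. What \S\ref{SecProof} proves is that the conclusion of Theorem \ref{ThmI} holds whenever $\int|\Riem|^2<\infty$ and the bounded circle action has no exceptional orbits outside a compact set. By Ozuch's theorem \cite{Ozu}, finite energy can in turn be replaced by $b_2(N)<\infty$.

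\section{The Conformal Metrics and Their Rigidity}

This section has two parts, which are independent of each other. We compute the scalar curvature of the metrics (\ref{EqnHpm}), and we prove the rigidity statement that will be applied to them.

\subsection{Reduction to the orbit space}

Let $X$ be a Killing field on an oriented Ricci-flat 4-manifold. Put $V=|X|^2$ and $F=dX_\flat$, and norm 2-forms so that $|e^1\wedge e^2|=1$. Since $\Ric=0$, the form $F$ is coclosed, so its self-dual and anti-self-dual parts $F^\pm$ are closed and coclosed. They are also $X$-invariant, so
\[
\alpha=i_XF^+,\qquad\beta=i_XF^-
\]
are closed. Using $\nabla X_\flat=\frac12F$ we find
\begin{equation}\label{EqnAlpha}
\alpha+\beta=-dV,\qquad|\alpha|^2=\tfrac12V|F^+|^2,\qquad\diver\alpha=-|F^+|^2,
\end{equation}
and likewise for $\beta$ and $F^-$. In particular $\Delta V=|F|^2$.

Where $V>0$, let $g_Q$ be the quotient metric on the local orbit space, and put $h=Vg_Q$ and $\theta=V^{-1}X_\flat$. On invariant functions $\Delta_g=V\Delta_h$. The twist form $\omega=*(X_\flat\wedge dX_\flat)$ equals $\pm(\alpha-\beta)$. The standard reduction \cite{Ger}, \cite{GH} of the Ricci-flat equation gives $\Ric_h=\frac12V^{-2}(dV\otimes dV-\omega\otimes\omega)$. Thus
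\begin{equation}\label{EqnReduction}
\begin{gathered}
g=V\theta^2+V^{-1}h,\qquad d\theta=\pm V^{-2}*_h(\alpha-\beta),\\
\Ric\nolimits_h=V^{-2}(\alpha\otimes\beta+\beta\otimes\alpha).
\end{gathered}
\end{equation}
If $\alpha=da$ and $\beta=db$, then (\ref{EqnAlpha}) becomes
\begin{equation}\label{EqnErnst}
\Delta a=-\frac2V|da|^2,\qquad\Delta b=-\frac2V|db|^2,
\end{equation}
and these equations hold in either of the metrics $g$ and $h$.

\subsection{The scalar curvature of $h_\pm$}\label{SubSecConformal}

Suppose $\alpha=da$, $\beta=db$ and $V=1-a-b$, where $a$, $b$ and $V$ are positive. Put $\hat a=a/(1-a)$ and $\hat b=b/(1-b)$. Then
\[
V=(1-a)(1-b)(1-\hat a\hat b),
\]
so $0<\hat a\hat b<1$. We may therefore define $U>0$ and $\Theta$ by
\begin{equation}\label{EqnPolar}
\hat a=e^{\Theta}\tanh U,\qquad\hat b=e^{-\Theta}\tanh U .
\end{equation}
Since $\cosh^2U=(V+ab)/V$, the metrics (\ref{EqnHpm}) are
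\[
h_+=\cosh^4(U/2)\,h,\qquad h_-=\sinh^4(U/2)\,h .
\]

\begin{lemma}\label{LemmaScal}
Each of $h_\pm$ has non-negative scalar curvature, vanishing exactly where $d\Theta=0$.
\end{lemma}
\begin{proof}
All norms and Laplacians are those of $h$. From (\ref{EqnReduction}) and (\ref{EqnPolar}),
\[
\Scal_h=\frac{2\langle da,db\rangle}{V^2}=\frac{2\langle d\hat a,d\hat b\rangle}{(1-\hat a\hat b)^2}
=2|dU|^2-\tfrac12\sinh^2(2U)\,|d\Theta|^2 .
\]
By (\ref{EqnErnst}) we have $\Delta\hat a=-2\hat b\,(1-\hat a\hat b)^{-1}|d\hat a|^2$, that is,
\[
\Delta\log\hat a=-\cosh(2U)\,|d\log\hat a|^2 .
\]
The same equation holds for $\hat b$. Averaging the two gives
\[
\Delta\log\tanh U=-\cosh(2U)\left(|d\log\tanh U|^2+|d\Theta|^2\right).
\]
Since $d\log\tanh U=2\,dU/\sinh(2U)$, the $|dU|^2$ terms cancel, leaving
\[
\Delta U=-\tfrac12\sinh(2U)\cosh(2U)\,|d\Theta|^2 .
\]
Let $\psi(U)$ be $\cosh(U/2)$ or $\sinh(U/2)$, so that $\psi''=\psi/4$. Then
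\begin{align*}
\psi^5\Scal_{\psi^4h}&=\psi\Scal_h-8\psi'\Delta U-2\psi|dU|^2\\
&=\tfrac12\,\psi\sinh(2U)\cosh(2U)\left(\frac{8\psi'}{\psi}-\tanh(2U)\right)|d\Theta|^2 .
\end{align*}
Here $8\psi'/\psi$ is $4\tanh(U/2)$ or $4\coth(U/2)$. Both exceed $\tanh(2U)$, because $\tanh$ is strictly concave on $(0,\infty)$.
\end{proof}

\subsection{Zero mass with edges and incomplete ends}\label{SubSecPMT}

Let $(Y,\gamma)$ be a connected oriented Riemannian 3-orbifold without boundary, whose local groups are all cyclic. It need not be complete. Its singular set is a disjoint union of curves, which we call edges, with cone angles $2\pi/k$, $k\ge2$. Write $Y_{reg}$ for their complement.

The space underlying $Y$ is an orientable 3-manifold, so it is spin. Restricting a spin structure gives one on $Y_{reg}$ that is bounding on each small circle linking an edge. Let $D$ be its Dirac operator, so $D^2=\nabla^*\nabla+\frac14\Scal$.

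\begin{lemma}\label{LemmaEdge}
If $\varphi$ is an $L^2$ spinor on $Y_{reg}$ with $D\varphi=0$, then $|\varphi|\in H^1_{loc}(Y)$.
\end{lemma}
\begin{proof}
First consider the Dirac operator $D_0$ of the flat model $(\RR^2/\ZZ_k)\times\RR$, defined on smooth spinors with compact support off the edge. We claim it is essentially self-adjoint (compare \cite{Chou}).

Suppose $D_0\phi=\pm i\phi$ with $\phi\in L^2$. Take the Fourier transform along the edge, with dual variable $\zeta$, and expand in angular modes. Because the spin structure is bounding, the angular frequencies in the polar frame are $\mu\in k(\ZZ+\frac12)$. Let $\rho$ be the distance to the edge. The two components of a mode solve modified Bessel equations in $\rho\sqrt{1+\zeta^2}$, of orders $|\mu-\frac12|$ and $|\mu+\frac12|$. One of these orders is at least $1$, and for such an order no non-zero solution lies in $L^2(\rho\,d\rho)$. So one component vanishes. The first order system expresses the other as $(\zeta\pm i)^{-1}$ times a differential expression in the first, so it vanishes too. This proves the claim.

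Now take an orbifold chart at a point of an edge, in which $\ZZ_k$ acts linearly and $\gamma$ is Euclidean up to $O(|x|^2)$. Cutting off at a small radius gives an invariant metric $\gamma'$ on $\RR^3$ that equals $\gamma$ near the origin, is Euclidean outside a small ball, and is as $C^1$-close to Euclidean as we like. Identify the two spinor bundles and their $L^2$ spaces in the usual way. The Dirac operator $D'$ of $\gamma'$ is then symmetric, and for $\phi$ compactly supported off the edge
\[
\|(D'-D_0)\phi\|\le\tfrac12\|\nabla\phi\|+C\|\phi\|=\tfrac12\|D_0\phi\|+C\|\phi\| .
\]
By the Kato-Rellich theorem $D'$ is essentially self-adjoint, and its closure has as domain the $H^1$-closure of these $\phi$. If $\chi$ is a cutoff function supported near the origin, then $\chi\varphi$ lies in the domain of the adjoint of $D'$. Hence it lies in that $H^1$-closure.
\end{proof}

Asymptotically flat ends and their mass are understood in the sense of Bartnik \cite{Bar}.

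\begin{proposition}\label{PropPMT}
Let $(Y,\gamma)$ be as above, and assume
\begin{itemize}
\item[(i)] $\Scal_\gamma\ge0$;
\item[(ii)] $Y$ has an asymptotically flat end of mass zero;
\item[(iii)] there are compactly supported Lipschitz functions $\chi_j$ on $Y$, equal to $1$ on any given compact set for large $j$, with $\sup_j\int|d\chi_j|^3<\infty$.
\end{itemize}
Then $Y$ has no edges and $\gamma$ is flat.
\end{proposition}
Condition (iii) is conformally invariant, and it is all we ask of the other ends of $Y$.
\begin{proof}
We first show that an $L^2$ spinor $\varphi$ on $Y_{reg}$ with $D\varphi=0$ must vanish. The refined Kato inequality \cite{CGH} says $|d|\varphi||^2\le\frac23|\nabla\varphi|^2$. With (i) this gives $|\varphi|\Delta|\varphi|\ge\frac12|d|\varphi||^2$, so $|\varphi|^{1/2}$ is subharmonic where it is positive.

For $\epsilon>0$ put $w=\max(|\varphi|^{1/2},\epsilon)$. This function is weakly subharmonic on $Y_{reg}$, and lies in $H^1_{loc}(Y)$ by Lemma \ref{LemmaEdge}. The edges have codimension two, hence capacity zero, so $w$ is weakly subharmonic on $Y$. Test against $\chi_j^2w^{1/3}$, and note that $dw=0$ almost everywhere on $\{w=\epsilon\}$. The Cauchy-Schwarz and H\"older inequalities give
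\[
\int\chi_j^2w^{-\frac23}|dw|^2\le36\int|d\chi_j|^2|\varphi|^{\frac23}
\le36\left(\int|d\chi_j|^3\right)^{\frac23}\left(\int_{\supp d\chi_j}|\varphi|^2\right)^{\frac13}.
\]
The right side tends to zero by (iii). So $w$ is constant for every $\epsilon$, and therefore $|\varphi|$ is constant. Since $Y$ has infinite volume, $\varphi=0$.

Now let $\psi_0$ be a smooth spinor supported in the asymptotically flat end, and equal near infinity to a non-zero constant spinor. Then $\nabla\psi_0\in L^2$. Let $\mathcal H$ be the completion of the compactly supported smooth spinors on $Y_{reg}$ in the norm
\[
\|D\xi\|^2=\int|\nabla\xi|^2+\tfrac14\Scal|\xi|^2 .
\]
By Hardy's inequality on the end, and the Poincar\'e inequality on connected compact domains in $Y_{reg}$, the elements of $\mathcal H$ are $H^1_{loc}$ spinors with $\xi/|x|\in L^2$ on the end.

Choose $\xi\in\mathcal H$ to minimize $\|D(\psi_0+\xi)\|$, and put $\psi=\psi_0+\xi$. Then $\varphi=D\psi$ is in $L^2$ and solves $D\varphi=0$ on $Y_{reg}$. By the first step, $D\psi=0$. Witten's identity \cite{Wit}, \cite{Bar} says that
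\[
\int|\nabla\psi|^2+\tfrac14\Scal|\psi|^2-|D\psi|^2
\]
is a multiple of the mass. It holds for compactly supported $\xi$, and so by continuity for $\xi\in\mathcal H$. Thus $\nabla\psi=0$ by (i) and (ii). Also $\psi\ne0$, since $\psi_0/|x|\notin L^2$.

A parallel spinor makes $\gamma$ Ricci-flat, and hence flat. The holonomy around an edge would be a rotation by $2\pi/k$, and neither lift of this rotation fixes a non-zero spinor. So there are no edges.
\end{proof}

\section{Proof of Theorems \ref{ThmI} and \ref{ThmII}}\label{SecProof}

Throughout this section $(N^4,g)$ is complete, connected, oriented, Ricci-flat and not flat, and $X$ is a Killing field with $\sup|X|=1$. We also assume $\int|\Riem|^2<\infty$. In Theorem \ref{ThmII} this follows from the asymptotics. In Theorem \ref{ThmI} the zero set of $X$ is compact, and Weber \cite[Theorem 1.2]{Web} proves that a complete Ricci-flat 4-manifold with such a Killing field has finite energy.

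\subsection{The potentials}\label{SubSecPotentials}

A parallel field would split $N$ locally and make it flat, so $F\not\equiv0$. Thus $V$ is a bounded non-constant subharmonic function, and $N$ is non-compact and non-parabolic. By the splitting theorem $N$ has one end.

Fix $o\in N$, and write $r=\dist(o,\cdot)$ and $B_r=B(o,r)$. By Li-Yau \cite{LY}, the minimal Green's function satisfies
\begin{equation}\label{IneqGreen}
C^{-1}\int_r^\infty\frac{s\,ds}{\Vol B_s}\le G(o,\cdot)\le C\int_r^\infty\frac{s\,ds}{\Vol B_s}.
\end{equation}

The $\epsilon$-regularity theorem of Cheeger-Tian \cite{CT} says that, for universal $\epsilon$ and $C$, a ball of radius $s$ in $N$ with energy less than $\epsilon$ has $|\Riem|\le Cs^{-2}$ on its concentric half. Hence $|\Riem|\le Cr^{-2}$. Pulling back by the exponential map, we may apply Schauder estimates at scale $r$ with uniform constants. Since $X$ is bounded and $\nabla^*\nabla X=0$, this gives
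\begin{equation}\label{IneqDX}
|\nabla^jX|\le C_jr^{-j}.
\end{equation}

\begin{lemma}\label{LemmaPotentials}
We have $V\to1$ at infinity. There are smooth $X$-invariant functions $a,b$ on $N$, each either positive or identically zero, with
\[
da=\alpha,\qquad db=\beta,\qquad V=1-a-b,
\]
and with $a,b\le C\,G(o,\cdot)$ outside a compact set. The field $X$ has a zero. Finally
\begin{equation}\label{IneqSum}
\sum_{j\ge0}\;4^j\sup_{2^j\le r\le2^{j+1}}|F|^2<\infty .
\end{equation}
\end{lemma}
\begin{proof}
When $\Ric\ge0$, the averages of a bounded subharmonic function over $B_s$ tend to its supremum as $s\to\infty$ \cite{PLi}. So the averages of $1-V$ tend to zero. Since $|dV|\le C/r$, volume doubling implies $V\to1$ uniformly.

The function $1-V$ is superharmonic with infimum zero, and non-negative harmonic functions on $N$ are constant. So the Riesz decomposition reads $1-V=\int G(\cdot,y)|F|^2dy$. Define
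\[
a=\int G(\cdot,y)\,|F^+|^2dy,\qquad b=\int G(\cdot,y)\,|F^-|^2dy .
\]
These are smooth and invariant, $a+b=1-V$, and each is positive or identically zero. By (\ref{EqnAlpha}), the form $\alpha-da$ is closed and coclosed. We have $|\alpha|\le C/r$ by (\ref{IneqDX}). We also have $|da|\le C/r$, because $0\le a\le1$ and $|\Delta a|\le C/r^2$. By Bochner's formula $|\alpha-da|^2$ is subharmonic, and it tends to zero, so $\alpha=da$. In the same way $\beta=db$.

On any open set where $V\ge c>0$, equation (\ref{EqnErnst}) shows that $e^{2a/c}-1$ is subharmonic. This function tends to zero at infinity. Take $c=\frac12$ outside a compact set. The maximum principle gives $a\le CG(o,\cdot)$ there, and similarly for $b$. If $X$ had no zero, some $c$ would work on all of $N$. Then $a=b=0$, which contradicts $F\not\equiv0$.

Lastly, $F$ is harmonic, so $\Delta|F|^2\ge-Cr^{-2}|F|^2$. Let $A_j=\{2^{j-1}\le r\le2^{j+2}\}$. The mean value inequality, volume doubling and (\ref{IneqGreen}) give
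\[
4^j\sup_{2^j\le r\le2^{j+1}}|F|^2\le\frac{C\,4^j}{\Vol B_{2^j}}\int_{A_j}|F|^2\le C\int_{A_j}G(o,y)|F|^2dy .
\]
The sum over $j$ is at most $3C(1-V(o))$.
\end{proof}

We record a consequence. Suppose $\Vol B_r\ge cr^3$ for large $r$. Then $a,b\le C/r$ by (\ref{IneqGreen}). Read (\ref{EqnErnst}) as the linear equation $\Delta a+2V^{-1}\langle\alpha,da\rangle=0$, whose coefficients are controlled by (\ref{IneqDX}). Schauder estimates and (\ref{EqnAlpha}) then give
\begin{equation}\label{IneqDecay}
|\nabla^ja|+|\nabla^jb|\le C_jr^{-1-j},\qquad|F|\le Cr^{-2}.
\end{equation}

\subsection{The end of the orbit space}\label{SubSecEnd}

From here through \S\ref{SubSecHalfFlat}, the flow of $X$ is a circle action, of least period $\ell$, with no exceptional orbits outside a compact set. The zero set is compact because $V\to1$, so the action is free outside a compact set.

We recall the structure of $Q=N/S^1$; see \cite{Fin}. The zero set consists of finitely many nuts and bolts, and $Q$ is an orientable topological 3-manifold whose boundary is the union of the bolts. Near a bolt, the action rotates the normal disks with weight $\pm1$. At an exceptional orbit, the isotropy group $\ZZ_k$ rotates the 3-dimensional slice about an axis. So if $Q^*$ denotes $Q$ with the nuts removed, then $(Q^*,g_Q)$ is an orbifold with boundary. Its local groups are cyclic, and its edges do not meet the boundary.

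\begin{lemma}\label{LemmaCubic}
Suppose a complete 4-manifold with $\Ric\ge0$ has an isometric circle action whose generator $X\not\equiv0$ satisfies $|X|\le1$. Then $\Vol B_r\le Cr^3$ for $r\ge1$.
\end{lemma}
\begin{proof}
Fix a principal orbit $O$, and consider a unit speed geodesic leaving $O$ orthogonally, up to its cut point. Let $S$ be the shape operator of the tubes about $O$, and let $H=\operatorname{tr}S$. Write the volume density in normal polar coordinates as $y(t)^2$. Then $H=2y'/y$, $y(0)=0$ and $y'(0)=1$.

The Jacobi field $X$ is tangent to the tubes, and it does not vanish, since there are no focal points. Moreover $\langle SX,X\rangle=\lambda|X|^2$, where $\lambda=(\log|X|)'$. Hence
\[
|S|^2\ge\lambda^2+\tfrac12(H-\lambda)^2\ge\tfrac12H^2-\lambda H .
\]
The Riccati inequality $H'+|S|^2\le0$ now gives $y''\le\lambda y'$, which says that $y'/|X|$ is non-increasing. As $|X|\le1$, we get $y\le Ct$. Integration gives the claim.
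\end{proof}

\begin{lemma}\label{LemmaEnd}
The end of $(Q,h)$ is simply connected, its asymptotic cone is $\RR^3$, and it has Euclidean volume growth. The estimates (\ref{IneqDecay}) hold.
\end{lemma}
\begin{proof}
We first show $H_1(N;\mathbb Q)=0$, by the packing argument of Anderson \cite{And}. The action has a fixed point, so it lifts to a circle action on the universal cover $\widetilde N$. By Lemma \ref{LemmaCubic}, $\widetilde N$ has at most cubic volume growth.

Suppose $\pi_1(N)$ has an element of infinite order. The part of a Dirichlet fundamental domain within distance $r$ of its center has volume $\Vol B_r$. For large $r$, at least $cr$ disjoint translates of this set lie in a ball of radius $2r$. So $\Vol B_r\le Cr^2$, and $N$ is parabolic, a contradiction. Thus $H_1(N;\mathbb Q)=0$. The orbits are connected, so $\pi_1(N)\to\pi_1(Q)$ is onto, and $H_1(Q;\mathbb Q)=0$ as well.

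Outside a compact set, $(Q,h)$ is a smooth Riemannian 3-manifold, and distance in it is comparable to $r$. By (\ref{EqnReduction}) its curvature is bounded by $C|F|^2$. So by (\ref{IneqSum}) there is a non-increasing function $\kappa$ with
\[
|\Riem\nolimits_h|\le\kappa(r),\qquad\int^\infty r\kappa(r)\,dr<\infty .
\]
Cap off this end smoothly in any way, to get a complete manifold. By Kasue \cite{Kas}, a manifold with such a curvature bound has a unique asymptotic cone, which is a metric cone.

Petrunin and Tuschmann \cite[Theorem A]{PT} prove the following for complete manifolds that have such a cone and satisfy $r^2|\Riem|\to0$. Each end is homeomorphic to $\Sigma\times[0,\infty)$ with $\Sigma$ closed. If the end is simply connected and the dimension is not four, its cone is Euclidean space of full dimension.

Removing $\Sigma\times(0,\infty)$ from $Q$ leaves a compact orientable 3-manifold with $H_1(\,\cdot\,;\mathbb Q)=0$. By Poincar\'e duality, all boundary components of such a manifold are spheres. So $\Sigma=S^2$, and the cone is $\RR^3$.

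The rescaled annuli have bounded curvature and a 3-dimensional limit, so they do not collapse, and the volume growth is Euclidean. The distant orbits have length close to $\ell$. Therefore $\Vol B_r\ge cr^3$ in $N$, and (\ref{IneqDecay}) follows.
\end{proof}

\subsection{The case that both potentials are positive}\label{SubSecDouble}

Assume $a>0$ and $b>0$. Then $P=\sqrt{V+ab}$ is smooth on $N$ and $P>|X|$. So the metrics $h_\pm=\frac14(P\pm|X|)^2g_Q$ are non-degenerate on $Q^*$.

Let $Y$ be the union of two copies of $Q^*$ along their boundaries, with $\gamma=h_+$ on the first copy and $\gamma=h_-$ on the second. If there are no bolts, take only the first copy. We check that Proposition \ref{PropPMT} applies.

\smallskip
{\it Smoothness.} Near a bolt $\Sigma$, the normal exponential map identifies $Q$ with $\Sigma\times[0,\epsilon)$, and $g_Q=dt^2+g_t$. Smooth invariant functions on $N$ correspond to smooth even functions of $t$. This applies to $P$. It also applies to the inner products of differentials of functions pulled back from $\Sigma$, and so to $g_t$. Finally $V$ is $t^2$ times a positive smooth even function, so $\pm|X|$ combine to a smooth odd function. Thus $\gamma$ is smooth across the bolts.

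\smallskip
{\it Condition (i).} This follows from Lemma \ref{LemmaScal}, and by continuity on the bolts.

\smallskip
{\it Condition (ii).} By (\ref{EqnReduction}) and (\ref{IneqDecay}), $\Riem_h=O(r^{-4})$. The function
\[
\cosh^2(U/2)=\tfrac12\left(1+\sqrt{1+ab/V}\right)
\]
is $1+O(r^{-2})$, and its first two derivatives are $O(r^{-3})$ and $O(r^{-4})$. So the curvature of $h_+$ is also $O(r^{-4})$. The end is simply connected and has Euclidean volume growth, so it is asymptotically flat by Bando-Kasue-Nakajima \cite{BKN}. Its Ricci curvature decays faster than $r^{-3-\delta}$ for some $\delta>0$, so its mass is zero \cite[Theorem 4.3]{Bar}.

\smallskip
{\it Condition (iii).} By conformal invariance we may compute with $g_Q$ on each copy. At infinity, cut off linearly between $r=s$ and $r=2s$; this region has volume $O(s^3)$. Near a nut $p$ we have $|X|\ge c\dist(p,\cdot)$, so the ball of radius $s$ about $p$ in $Q$ also has volume $O(s^3)$. Cut off linearly there between distances $s/2$ and $s$. In both cases $\int|d\chi|^3$ is bounded independently of $s$.

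\smallskip
We conclude that $\gamma$ is flat and that there are no exceptional orbits.

There are no nuts either. Suppose $p$ were one. Rescale $h_+$ about $p$. Away from the vertex, the rescalings converge smoothly to a constant multiple of the quotient metric of $\RR^4$ by a linear circle action with two non-zero weights. The horizontal distribution of this action is not integrable, so by O'Neill's formula the limit is not flat. This contradicts the flatness of $h_+$. Since $X$ has a zero, there is at least one bolt, and so both $h_+$ and $h_-$ are flat.

We now identify the metric. By Lemma \ref{LemmaScal}, $\Theta$ is constant. We have $h_-=\sigma^{-2}h_+$, where
\[
\sigma=\coth^2(U/2)=\frac{P+|X|}{P-|X|}.
\]
This function is smooth and proper on $Q$, and it takes its minimum value $1$ exactly on $\partial Q$. Since both metrics are flat, the conformal change formula for the Ricci tensor gives, in the metric $h_+$,
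\[
\nabla^2\sigma=2c\,h_+,\qquad|d\sigma|^2=4c\,\sigma .
\]
The first equation and flatness make $c$ constant. It is positive because $\sigma$ is not constant.

Put $s_0=c^{-1/2}$ and $s=s_0\sqrt\sigma$. Then $|ds|=1$ and $\nabla^2(s^2)=2h_+$. Hence $Q=[s_0,\infty)\times\Sigma$ and $h_+=ds^2+s^2g_\Sigma$. Flatness gives $g_\Sigma$ curvature $1$. As $\Sigma$ is connected and orientable, it is the unit sphere.

Set
\[
m=2s_0\cosh\Theta,\qquad n=2s_0\sinh\Theta,\qquad R=s+s_0^2/s+m .
\]
From $\tanh(U/2)=s_0/s$ we get $h=(1-s_0^2/s^2)^2h_+$ and $\tanh U=2s_0/(R-m)$. With (\ref{EqnPolar}), this gives
\[
h=dR^2+(R^2-2mR+n^2)g_{S^2},\qquad a=\frac{m+n}{R+n},\qquad b=\frac{m-n}{R-n}.
\]
Substituting in (\ref{EqnReduction}) gives exactly (\ref{EqnBolt}). A circle bundle with connection over a simply connected base is determined by its curvature, so this describes $N$ globally.

The bolt lies at $R_+=m+2s_0$, and $R_+>|n|$. Smoothness there requires $\ell=4\pi/V'(R_+)=4\pi R_+$. The Euler number $e$ of the bundle therefore satisfies
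\[
|e|=\frac{8\pi|n|}{\ell}=\frac{2|n|}{R_+}<2 .
\]
If $e=0$ then $n=0$, and $g$ is Schwarzschild. If $|e|=1$ then $R_+=2|n|$, so $m=\frac54|n|$, and $g$ is Taub-bolt.

\subsection{The case that one potential vanishes}\label{SubSecHalfFlat}

After a choice of orientation we have $b\equiv0$, and so $F^-\equiv0$. There are no bolts, since $|F^+|=|F^-|\ne0$ along a bolt. By (\ref{EqnReduction}) and (\ref{EqnErnst}), $h$ is flat, $f=V^{-1}$ is $h$-harmonic, and $d\theta=\pm*_hdf$.

The Killing identity expresses $\nabla F^-$ as the contraction of $X$ with the anti-self-dual Weyl tensor, so that tensor vanishes. Thus $g$ is locally hyperk\"ahler, and $X$ preserves the hyperk\"ahler forms. At a nut the weights have absolute value $1$, and the hyperk\"ahler moment map is the Hopf map to leading order. As usual, it identifies a neighborhood of the nut in $(Q,h)$ isometrically with a ball in $\RR^3$.

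So $(Q,h)$ is a complete flat orbifold without boundary, and hence is the quotient of $\RR^3$ by a discrete group. By Lemma \ref{LemmaEnd} the group is trivial. Now $f$ is positive and harmonic away from the nuts $x_i\in\RR^3$, and tends to $1$ at infinity. By B\^ocher's theorem, $f=1+\sum c_i|x-x_i|^{-1}$. The circle bundle over a small sphere about $x_i$ has Euler number $\pm1$, so $4\pi c_i=\ell$. This is (\ref{EqnMTN}), and Theorem \ref{ThmI} is proved.

\subsection{The ALF case}

To prove Theorem \ref{ThmII} we show that $X$ satisfies the hypothesis of Theorem \ref{ThmI}. Let $T$ be the generator of the given circle fibration at infinity, with $\eta(T)=1$, and let $\ell$ be its period. The volume growth is cubic, so (\ref{IneqDecay}) holds. Also $|\Riem|=O(r^{-2-\delta})$.

Consider the frame consisting of $T$ and the horizontal lifts of $\partial_1,\partial_2,\partial_3$. Its covariant derivatives are $O(r^{-1-\delta})$, and $|\nabla X|=O(r^{-2})$. So the components of $X$ in this frame converge at infinity to constants $(c,v)\in\RR\times\RR^3$, with $c^2+|v|^2=1$.

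The set where $|\Riem|$ is maximal is compact and preserved by the flow, so every orbit of $X$ is bounded. If $v\ne0$, then $x\cdot v$ would increase without bound along an orbit starting far out in the direction of $v$. So $v=0$ and $X=\pm T+o(1)$. In particular, the time-$\ell$ map $\phi$ of $X$ moves points by a distance that tends to zero at infinity.

We claim $\phi$ is the identity. Take a ray $\mathfrak r$ starting at any point of $N$. For large $t$, write the geodesic $\phi(\mathfrak r(t))$ in Fermi coordinates along $\mathfrak r$ as $(t,0)+Z(t)$, where $Z(t)\to0$. The Christoffel symbols at this point are $O(t^{-2-\delta}|Z|)$, so $|Z''|\le Ct^{-2-\delta}|Z|$. Then $Z'$ has a limit, which must be zero. Integrating twice from infinity gives
\[
\sup_{t\ge t_0}|Z|\le Ct_0^{-\delta}\sup_{t\ge t_0}|Z| ,
\]
so $Z$ vanishes for large $t$. The two geodesics therefore coincide, and $\phi$ fixes the starting point of $\mathfrak r$. This proves the claim.

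So the flow is periodic. Since $X=\pm T+o(1)$, a distant orbit cannot close up in time $\ell/2$ or less. The action is therefore free outside a compact set, and Theorem \ref{ThmI} applies.

Finally, $|e|$ is determined by the first homology of the end. It is $0$ for Schwarzschild, $1$ for Taub-bolt, and the number of centers for multi-Taub-NUT. Theorem \ref{ThmII} follows.

\end{document}
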